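\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PHP}{\mathit{PHP}}
\newcommand{\FPHP}{\mathit{FPHP}}
\newcommand{\PM}{\mathit{PM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\Tests}{\mathcal{T}}

\title{Nearly Optimal Resolution Lower Bounds for Weak Pigeonhole
Principle and Perfect Matching Formulas over Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential resolution lower bounds for functional pigeonhole
principle and perfect matching formulas over bipartite graphs of left degree
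$\Delta$ and expansion $(1-\eps)\Delta$, for a small constant $\eps$ and up to
weakly exponentially many pigeons. The bounds of [de Rezende, Nordstr\"om,
Risse and Sokolov~'25] need $\eps\to0$ once the number of pigeons is
superpolynomial. With $n$ holes, our bound reaches
$\exp(\sqrt n/\mathrm{polylog}\,n)$ on sparse random graphs, and on complete
graphs it has this value for any number of pigeons. This improves the bound
$\exp(\Omega(n^{1/3}))$ of [Razborov~'01,~'03,~'04] and matches the upper bound
of [Buss and Pitassi~'97] up to a polylogarithmic factor in the exponent. The
proofs combine the pseudo-width method with an adversary that protects small
random sets of edges, chosen so that resampling does not help the prover.
\end{abstract}

\section{Introduction}

Proof complexity asks how long a certificate of unsatisfiability must be in a
given proof system. For resolution, a basic test case is the statement that $m$
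pigeons do not fit into $n$ holes. When $m$ is much larger than $n$, a rough
count suffices to prove it, so the length of the shortest proof measures how
well resolution counts approximately.

Let $G=(P\mathbin{\dot\cup}H,E)$ be a bipartite graph with $m$ pigeons $P$ and
$n$ holes $H$. There is a variable $x_{ij}$ for every edge $(i,j)$, and there
are four kinds of axioms:
\begin{align*}
&\textstyle\bigvee_{j\in N(i)}x_{ij} && \text{for } i\in P
  && \text{(pigeon axioms),}\\
&\overline{x}_{ij}\vee\overline{x}_{i'j} && \text{for } i\ne i'\in N(j)
  && \text{(hole axioms),}\\
&\overline{x}_{ij}\vee\overline{x}_{ij'} && \text{for } j\ne j'\in N(i)
  && \text{(functionality axioms),}\\
&\textstyle\bigvee_{i\in N(j)}x_{ij} && \text{for } j\in H
  && \text{(onto axioms).}
\end{align*}
The \emph{pigeonhole principle formula} $\PHP(G)$ consists of the first two
kinds, the \emph{functional} formula $\FPHP(G)$ of the first three, and the
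\emph{perfect matching formula} $\PM(G)$ of all four. Adding axioms, adding
pigeons and removing edges all make lower bounds harder to prove.

\subsection{Previous Work}

Haken~\cite{Hak85} proved the bound $\exp(\Omega(n))$ for $K_{n+1,n}$. Width
arguments~\cite{BW01} extend it to sparse expanders, but stop at $n^2$ pigeons.
Buss and Pitassi~\cite{BP97} showed that many pigeons do help:
$\PHP(K_{m,n})$ has refutations of length
$\exp(O(n\log n/\log m+\log m))$, and hence of length
$\exp(O(\sqrt{n\log n}))$ for all large enough $m$ (see also the
survey~\cite{Razb02}). By restriction, these upper bounds hold for all three
formulas over every graph.

After results for fragments of resolution such as the rectangular
calculus~\cite{RWY02}, Raz~\cite{Raz04} proved an exponential lower bound for
arbitrary $m$. Razborov then introduced the pseudo-width method. He obtained
$\exp(\Omega(\sqrt{n/\log m}))$ for $\PHP(K_{m,n})$~\cite{Razb01}, and
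$\exp(\Omega(n/\log^2m))$ for $\FPHP(K_{m,n})$~\cite{Razb03} and
$\PM(K_{m,n})$~\cite{Razb04}. Each of these gives $\exp(\Omega(n^{1/3}))$ for
arbitrary $m$. To our knowledge the exponent $1/3$ has not been improved since.

The work closest to ours is that of de Rezende, Nordstr\"om, Risse and
Sokolov~\cite{dRNRS25}, who carried the method over to sparse graphs. Suppose
that $G$ has left degree $\Delta$ and that sets of up to $r$ pigeons expand by a
factor $(1-\eps)\Delta$. Under side conditions on the parameters, their main
theorem gives the bound $\exp(\Omega(\eps^2r/m^{4\eps}))$ for $\FPHP(G)$, and
they prove a similar bound for $\PM(G)$. For constant $\eps$ this says nothing
once $m$ exceeds a fixed polynomial in $r$. They ask whether constant $\eps$
suffices. They also ask whether $1/2$ is the right exponent for complete graphs.

\subsection{Our Results}

We answer both questions positively. Our main result is
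Theorem~\ref{thm:main}, and the following is a special case of it.

\begin{theorem}[Informal]\label{thm:intro-exp}
Let $G$ have left degree $\Delta$, where $\max\{250,\log m\}\le\Delta\le
r^{1/9}$, and let all sets of at most $r$ pigeons expand by a factor
$(1-\frac1{250})\Delta$. Then $\FPHP(G)$ requires resolution length
$\exp(\Omega(\sqrt{r\Delta/\log r}))$. So does $\PM(G)$ if all holes have degree
at least $2(r\Delta)^4$.
\end{theorem}

For random graphs we reach the smallest possible degree, up to a constant
factor, throughout the range of $m$ below.

\begin{theorem}[Informal]\label{thm:intro-rand}
Fix $\gamma>0$ and let $n^5\le m\le\exp(n^{1/2-\gamma})$. For a random graph $G$
of left degree $\Theta_\gamma(\log m/\log n)$, the formula $\PM(G)$ requires
resolution length $\exp(n^{1/2-\gamma})$ asymptotically almost surely.
\end{theorem}

The corresponding result in~\cite{dRNRS25} has $m\le n^{O(\log n)}$ and degree of
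order $\log^3m/\log^2n$. With a logarithmic factor more in the degree, our bound
rises to $\exp(\sqrt n/\mathrm{polylog}\,n)$. This determines the complexity of
the weak pigeonhole principle up to logarithmic factors in the exponent.

\begin{theorem}[Informal]\label{thm:intro-dense}
For every $m>n$, the formulas $\FPHP(K_{m,n})$ and $\PM(K_{m,n})$ require
resolution length $\exp(\Omega(\sqrt n/\log^{5/2}n))$. The formula
$\PHP(K_{m,n})$ requires length $\exp(\Omega(\sqrt{n/\log n}))$, and also
length $\exp(\Omega(n/(\log m\log n)))$.
\end{theorem}

The last bound is within a factor $O(\log^2n)$ in the exponent of the
Buss--Pitassi trade-off for all $m\le\exp(\sqrt{n\log n})$.

Our bounds do not supersede the earlier ones everywhere. For $\FPHP$ and $\PM$
our exponent never exceeds $\sqrt n$. When $m$ is small and $G$ is complete or
has expansion $(1-o(1))\Delta$, the bounds of~\cite{Razb03,Razb04,dRNRS25} can
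therefore be larger. For $\PM(G)$ we also need larger hole degrees
than~\cite{dRNRS25}.

\subsection{Techniques}

We use the adversary view of resolution~\cite{Pud00}. Given a refutation of
length $2^\ell$, the adversary walks from the empty clause towards the axioms.
Each clause forbids the edges that would satisfy it, and the adversary holds a
set of edges that are not forbidden.

Consider first $\PHP(K_{m,n})$. As in~\cite{Razb01,Razb03}, every pigeon gets a
threshold, and it becomes \emph{alert} when the forbidden fraction of its edges
reaches that threshold. It is \emph{overrun} when the fraction has grown by a
further $\delta\approx1/\log m$. The thresholds are chosen so that a clause with
$O(\ell)$ overrun pigeons has $O(\ell)$ alert ones. An alert pigeon protects
itself by holding a random set of holes, which we call its \emph{patrol}. Such
random multi-valued assignments go back to~\cite{Raz04,Razb01}; see also the
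adversary of Khaniki, Pich and Sokolov~\cite{KPS26}. A patrol of
$\ell/\delta$ holes stops its pigeon from being overrun in any clause. All
patrols then fit if $\ell^2\log m\lesssim n$, which is the bound
of~\cite{Razb01}.

We use patrols of only $O(\delta^{-1}\log\ell)$ holes, which fit if
$\ell\log m\log\ell\lesssim n$. Such a patrol fails against a given clause with
probability $1/\mathrm{poly}(\ell)$, and we need that no clause sees more than
$O(\ell)$ failures at once. Independence is not available, because the prover
can make a pigeon resample until its patrol fails and then turn to the next
pigeon. Our first new ingredient, Lemma~\ref{lem:sampling}, shows that the
adversary can choose its samples so that such retries achieve nothing.

A functional pigeon cannot hold several holes. Our second new ingredient is to
give the patrols to \emph{clauses}. Call a clause \emph{diffuse} if its
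forbidden edges are spread over many holes and over a very large polynomial
number of pigeons. Each diffuse clause gets a threshold and a patrol, which is
now a matching. There are up to $2^\ell$ such clauses, so $\delta\approx1/\ell$,
and the patrols fit if $\ell^2\log n\lesssim n$. A clause that is not diffuse
involves only polynomially many pigeons, apart from a few holes. This is why
constant expansion suffices: on these clauses we can run the argument
of~\cite{Razb03,dRNRS25} as if $m$ were polynomial.

The two arguments interfere when a patrol is dismissed but the current clause
still depends on one of its edges. Since patrols pick their pigeons from a very
large pool, the same sampling lemma shows that there are only $O(\ell)$ such
pigeons at any time.

\subsection{Outline of This Paper}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:tools} collects
four tools. Section~\ref{sec:php} develops patrols and applies them to
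$\PHP(G)$. Section~\ref{sec:main} treats $\FPHP(G)$ and $\PM(G)$, and
Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the base $2$ logarithm and $[t]=\{1,\dots,t\}$.

\subsection{Proof Complexity}

Clauses are sets of literals. A \emph{resolution refutation} of a formula is a
sequence $\pi$ of clauses ending in the empty clause $\bot$. Each clause is an
axiom, or the resolvent $A\vee B$ of earlier clauses $A\vee x$ and
$B\vee\overline x$, or a superset (\emph{weakening}) of an earlier clause. The
earlier clauses used are its \emph{premises}. The \emph{length} of $\pi$ is its
number of clauses, and we may assume that no clause is repeated. A \emph{walk}
starts at $\bot$ and repeatedly moves to a premise of the current clause, so it
ends at an axiom.

Setting variables to $0$ shows that a refutation of any of our formulas over $G$
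yields a refutation, no longer, of the same formula over any graph obtained by
deleting edges. We may also delete pigeons whose pigeon axioms do not occur in
the refutation.

\subsection{Concentration Inequalities}

If $X$ is a sum of independent random variables with values in $[0,1]$, the
Chernoff bounds state that
\begin{equation}\label{eq:chernoff}
\Pr[X\le\Ex X/2]\le\eu^{-\Ex X/8}
\qquad\text{and}\qquad
\Pr[X\ge a]\le2^{-a}\quad\text{for }a\ge6\,\Ex X .
\end{equation}

\subsection{Graph Theory}

For a vertex $v$ we let $N(v)$ be its neighbours and $E(v)$ its edges, and we
extend both to sets by taking unions. The graph $G$ is an
\emph{$(r,\Delta,c)$-expander} if every pigeon has degree at most $\Delta$ and
$|N(S)|\ge c|S|$ for all $S\subseteq P$ with $|S|\le r$. In
$G\sim\mathcal G(m,n,\Delta)$ every pigeon independently picks a uniformly
random set of $\Delta$ holes.

\begin{lemma}\label{lem:random}
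Let $0<\eps<1$, $m\ge2$, $\chi=m^{2/(\eps\Delta)}$ and
$r=\lfloor\eps n/(6\chi\Delta)\rfloor\ge1$. Then $G\sim\mathcal G(m,n,\Delta)$
is an $(r,\Delta,(1-\eps)\Delta)$-expander with probability at least
$1-1/(m-1)$.
\end{lemma}

\begin{proof}
Reveal the edges of a set of $a\le r$ pigeons one at a time. Each edge hits an
already seen hole with conditional probability at most
$a\Delta/(n-\Delta)\le\eps/(3\chi)$. This happens at least
$k=\lceil\eps a\Delta\rceil$ times with probability at most
$\binom{a\Delta}{k}(\eps/(3\chi))^k\le\chi^{-k}\le m^{-2a}$. Now sum over the at
most $m^a$ sets of each size $a$.
\end{proof}

\section{Four Key Technical Tools}\label{sec:tools}

The first three tools are versions of known lemmas, which we prove in the form
we need.

\subsection{Filtering}

This is the filter lemma of Razborov~\cite{Razb03}, with the parameter $\alpha$
introduced in~\cite{dRNRS25}.

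\begin{lemma}[Filter lemma]\label{lem:filter}
Let $t$ and $w\ge\ell$ be positive integers and let $\alpha\ge1$. Consider at
most $2^\ell$ functions $p:I\to\mathbb R_{\ge0}$ on a finite set $I$, each
nonzero on at most $\alpha^{t-1}$ points. There are thresholds $\theta_u\in[t]$,
for $u\in I$, such that each of the functions satisfies
\[
|\{u:p(u)\ge\theta_u+1\}|<w\quad\Longrightarrow\quad
|\{u:p(u)\ge\theta_u\}|\le54\alpha w .
\]
\end{lemma}

\begin{proof}
Choose the thresholds independently with $\Pr[\theta_u\le x]=\alpha^{x-t}$ for
$x\in[t]$. Fix $p$, and let $X$ and $Y$ be the sizes of the sets on the left and
on the right. If $p(u)\ge2$, then
$\Pr[\theta_u\le p(u)]\le\alpha\Pr[\theta_u\le p(u)-1]$. Points with
$0<p(u)<2$ contribute at most $\alpha^{1-t}$ each to $\Ex Y$. Hence
$\Ex Y\le\alpha\Ex X+1$.

If $\Ex X\ge8w$, then $\Pr[X<w]\le\eu^{-w}$ by~\eqref{eq:chernoff}. Otherwise
$\Ex Y\le9\alpha w$ and $\Pr[Y\ge54\alpha w]\le\eu^{-w}$. A union bound
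finishes the proof, as $2^\ell\eu^{-w}<1$.
\end{proof}

\subsection{Graph Closure}

Closures in expanders come from~\cite{ABRW04,AR03} and were applied to
pseudo-width in~\cite{dRNRS25}.

\begin{lemma}[Closure lemma]\label{lem:closure}
Let $G$ be an $(r,\Delta,(1-\eps)\Delta)$-expander with
$1/\Delta\le\eps\le1/4$, and let $B\subseteq H$ have size at most
$\eps r\Delta/4$. There is a set $S\subseteq P$ of size at most
$|B|/(\eps\Delta)\le r/4$ with the following property. For every
$X\subseteq P\setminus S$ with $|X|\le r/2$ there are pairwise disjoint sets
$F_i\subseteq N(i)\setminus(B\cup N(S))$, for $i\in X$, each of size at least
$(1-3\eps)\Delta$.
\end{lemma}

\begin{proof}
Put $k=\lfloor(1-2\eps)\Delta\rfloor\ge(1-3\eps)\Delta$. Among the sets of at
most $r$ pigeons, let $S$ maximize $\phi(S)=k|S|-|N(S)\setminus B|$. By
expansion, $0\le\phi(S)\le|B|-\eps\Delta|S|$, which bounds $|S|$. For
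$X'\subseteq X$, the inequality $\phi(S\cup X')\le\phi(S)$ says that
$|N(X')\setminus(B\cup N(S))|\ge k|X'|$. Apply Hall's theorem to $k$ copies of
every pigeon in $X$.
\end{proof}

\subsection{Avoiding Boxes}

The next lemma is the dual form of the ``lossy counting'' by tensor products
in~\cite{Razb03,dRNRS25}. The same polynomial argument is used for line
percolation in~\cite{BBLN18}.

\begin{lemma}[Box lemma]\label{lem:box}
For $i\in P$, let $\Omega_i$ be a finite set and let $1\le k_i\le|\Omega_i|$ be
an integer. Give a box $\prod_iA_i\subseteq\prod_i\Omega_i$ the \emph{weight}
$\prod_i\min\{1,|A_i|/k_i\}$. For every family of boxes of total weight less
than $1$ there is a nonempty set $U\subseteq\prod_i\Omega_i$, disjoint from all
the boxes, with the following property. If $f\in U$, $i\in P$ and
$F\subseteq\Omega_i$ has size at least $k_i$, then $f(i)$ can be reset to some
element of $F$ without leaving $U$.
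\end{lemma}

\begin{proof}
Identify each $\Omega_i$ with a set of reals. The polynomials of degree less
than $k_i$ in the $i$th variable, for all $i$, form a space of dimension
$\prod_ik_i$. Such a polynomial vanishes on $\prod_iA_i$ as soon as it vanishes
on a sub-box with sides of size $\min\{|A_i|,k_i\}$. So vanishing on all the
boxes imposes fewer than $\prod_ik_i$ linear conditions, and some nonzero
polynomial satisfies them.

Let $U$ be the set of points of $\prod_i\Omega_i$ where this polynomial does not
vanish. It is nonempty because $|\Omega_i|\ge k_i$. On the line through $f\in U$
in direction $i$ the polynomial is nonzero, so it has fewer than $k_i$ roots
there.
\end{proof}

\subsection{Sampling with Departures}

Fix a finite nonempty set $\Tests$ of \emph{tests} and a positive integer $M$.
\emph{Tokens} arrive one at a time and depart in any order, and at most $M$ are
present at once. Every token has a \emph{score} $\sigma(\tau)\ge0$ on each test
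$\tau$. Its scores may decrease over time but never increase. The \emph{total}
of a test is the sum of the scores of the tokens present, and the potential is
\[
\Psi=\sum_{\tau\in\Tests}2^{\mathrm{total}(\tau)} .
\]
An arrival is \emph{cheap} if it increases $\Psi$ by at most $|\Tests|/M$.

Exponential potentials are standard in derandomization and load balancing, and
random assignments under adaptive deletions are studied in~\cite{BSS22,HP26}
by means of resampling. What we need is a bound that does not depend on the
duration of the process and never moves a token that is present.

\begin{lemma}[Sampling lemma]\label{lem:sampling}
Suppose that all arrivals so far have been cheap.
\begin{enumerate}
\item We have $\Psi\le2|\Tests|$. In particular, every total is at most
$\log(2|\Tests|)$.
\item If the next token is random and $\Ex\,2^{\sigma(\tau)}\le1+1/(4M)$ for
every $\tau$, then its arrival is cheap with probability at least $1/2$.
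\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_a$ be the current scores of the tokens present, in
order of arrival. Telescoping gives
\[
\Psi=|\Tests|+\sum_{b=1}^a\ \sum_{\tau\in\Tests}
\bigl(2^{\sigma_b(\tau)}-1\bigr)\,2^{\sigma_1(\tau)+\dots+\sigma_{b-1}(\tau)} .
\]
When token $b$ arrived, tokens $1,\dots,b-1$ were present, possibly along with
others, and all scores were at least what they are now. So the $b$th inner sum
is at most the increase of $\Psi$ caused by that arrival, which is at most
$|\Tests|/M$. As $a\le M$, part~1 follows.

In part~2 the increase is nonnegative and has expectation at most
$\Psi/(4M)\le|\Tests|/(2M)$. Apply Markov's inequality.
\end{proof}

\section{Lower Bounds for Weak Graph PHP Formulas}\label{sec:php}

The goal of this section is the following theorem. For $G=K_{m,n}$ it gives the
second half of Theorem~\ref{thm:intro-dense}.

\begin{theorem}\label{thm:php}
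Let $G$ have $m\ge2$ pigeons, each of degree at least $d\ge2$. Then resolution
requires length
\[
\exp\left(\Omega\left(\max\left\{\frac{d}{\log m\,\log d},\
\sqrt{\frac d{\log d}}\right\}\right)\right)
\]
to refute $\PHP(G)$.
\end{theorem}

We set up patrols in enough generality to reuse them in
Section~\ref{sec:main}.

\subsection{Guards and Patrols}\label{sec:guards}

Let $\pi$ be a refutation of length at most $2^\ell$, where $\ell\ge1$ is an
integer. Suppose that every clause $C\in\pi$ has a set $D(C)\subseteq E$ of
\emph{forbidden edges}, with $D(\bot)=\emptyset$. Given positive integers
$t\le\ell+1$ and $M$, put
\[
h=3\ell+2,\quad W=648\ell,\quad \delta=\frac1{t+1},\quad
q=\lceil\log4M\rceil,\quad T=4q(t+1),
\]
and let $s$ be a real number with
\begin{equation}\label{eq:s}
s\ge2^{16}\,t\,q\,\ell .
\end{equation}

\begin{definition}[Guards]
A \emph{guard} $u$ consists of a clause $C_u\in\pi$ and a probability
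distribution $\nu_u$ on $D(C_u)$ such that $\nu_u(E(j))\le1/s$ for every hole
$j$.
\end{definition}

Fix a set of at most $2^{t-1}$ guards. Apply Lemma~\ref{lem:filter} with
$\alpha=2$ and $w=h+1\le6\ell$ to the functions $u\mapsto\nu_u(D(C))/\delta$,
for $C\in\pi$. Say that $u$ is \emph{alert} at $C$ if
$\nu_u(D(C))\ge\theta_u\delta$, and \emph{overrun} at $C$ if
$\nu_u(D(C))\ge(\theta_u+1)\delta$. Then no guard is alert at $\bot$, every
guard $u$ is overrun at $C_u$, and
\begin{equation}\label{eq:filter}
\text{a clause with at most $h$ overrun guards has at most $W$ alert guards.}
\end{equation}
A step of a walk from $C$ to $C'$ is \emph{small} if
$\nu_u(D(C')\setminus D(C))\le\delta/2$ for all guards $u$.

When a guard $u$ becomes alert during a walk, it receives a \emph{patrol}, which
is a nonempty set of edges in the support of $\nu_u$. The patrol stays unchanged
and \emph{on duty} for as long as $u$ remains alert. Patrols are tokens in the
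sense of Lemma~\ref{lem:sampling}, with the following tests.
\begin{itemize}
\item There is an \emph{overrun test} for every $C\in\pi$. A patrol on duty
scores $1$ if its guard is overrun at $C$ and the patrol is disjoint from
$D(C)$. Otherwise it scores $0$.
\item There is a \emph{load test} for every triple $(u,C',C'')$ with
$\nu_u(D(C'')\setminus D(C'))\ge\delta/2$. Let $\xi$ be the restriction of
$\nu_u$ to $D(C'')\setminus D(C')$, scaled down to total mass $\delta/2$. The
\emph{load} of a hole $j$ is $s\,\xi(E(j))\in[0,1]$, and the load of a patrol is
the sum of the loads of its holes. A patrol on duty, of any guard, scores
$\max\{0,\text{load}-4q\}$.
\end{itemize}
All tokens other than patrols on duty score $0$ on these tests. We allow up to
$2^\ell$ \emph{extra tests}. Then $|\Tests|\le2^{3\ell+1}$, so every total is at
most $h$ as long as all arrivals are cheap.

\begin{lemma}\label{lem:step}
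Suppose that all arrivals have been cheap and that the step from $C$ to $C'$ is
small. Suppose also that every guard alert at $C$ has a patrol on duty that is
disjoint from $D(C')$. Then $C'\ne C_u$ for all guards $u$, and at most $W$
guards are alert at $C'$.
\end{lemma}

\begin{proof}
Since the step is small, a guard overrun at $C'$ is alert at $C$. Its patrol
therefore scores $1$ on the overrun test of $C'$. So there are at most $h$ such
guards, and~\eqref{eq:filter} applies. If $C'=C_u$, then $u$ is one of them. Its
patrol would then be a nonempty subset of $D(C')$, a contradiction.
\end{proof}

Suppose that $u$ becomes alert in a small step to $C'$. To \emph{sample a
patrol} for $u$, draw edges $e_1,\dots,e_T$ independently from $\nu_u$ and go
through them in order. Accept $e_a$ unless
\begin{itemize}
\item it lies in $D(C')$, or
\item its hole is used by a patrol on duty or by an edge accepted earlier, or
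\item it lies in a \emph{veto set} $V_a$. This set is specified by the
application, may depend on $e_1,\dots,e_{a-1}$, and must satisfy
$\nu_u(V_a)\le\delta/8$.
\end{itemize}
The patrol is the set of accepted edges.

\begin{lemma}[Patrol lemma]\label{lem:patrol}
Suppose that all arrivals have been cheap and that at most $W$ patrols are on
duty. Suppose also that the sampled patrol satisfies
$\Ex\,2^{\sigma(\tau)}\le1+1/(4M)$ for every extra test $\tau$. Then some
outcome of the sampling is nonempty and has a cheap arrival.
\end{lemma}

\begin{proof}
We verify the same inequality for the other tests.

Consider a load test with measure $\xi$. The load of the hole of $e_a$ lies in
$[0,1]$ and has expectation $\sum_j\nu_u(E(j))\,s\,\xi(E(j))\le\delta/2$. As
$2^y\le1+y$ on $[0,1]$, the patrol satisfies
$\Ex\,2^{\text{load}}\le(1+\delta/2)^T\le\eu^{2q}\le2^{3q}$. Hence
$\Ex\,2^{\sigma}\le1+2^{-q}\le1+1/(4M)$.

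Consider next the overrun test of a clause $C''$. We may assume that $u$ is
overrun at $C''$, as the score is $0$ otherwise. Since $u$ has just become alert
in a small step, $\nu_u(D(C'))<(\theta_u+\frac12)\delta$. So $(u,C',C'')$ is a
load test. Let $\xi\le\nu_u$ be its measure.

The total of this load test is at most $h$. Therefore the holes used by patrols
on duty and by earlier accepted edges have load at most
\[
4qW+h+T\le(2592+5+12)\,q\ell\le s\delta/8 ,
\]
where the last step uses~\eqref{eq:s}. The edges at these holes thus have
$\xi$-mass at most $\delta/8$, and the same is true of $V_a$. The support of
$\xi$ lies in $D(C'')\setminus D(C')$. So, whatever the earlier draws were,
$e_a$ is an accepted edge of $D(C'')$ with probability at least
$\delta/2-\delta/4=\delta/4$. The patrol misses $D(C'')$ with probability at
most $(1-\delta/4)^T\le\eu^{-q}\le1/(4M)$, as required.

Taking $C''=C_u$ shows that the patrol is empty with probability at most $1/4$.
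By Lemma~\ref{lem:sampling}, its arrival is cheap with probability at least
$1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:php}}

Let $t=1+\min\{\ell,\lceil\log m\rceil\}$, $M=W$ and $s=d$. We show that there
is no refutation $\pi$ of length at most $2^\ell$ if~\eqref{eq:s} holds. This
proves the theorem, since $q=O(\log d)$ for $\ell\le d$.

Following the translation to positive clauses in~\cite{BP97}, put
\[
D(C)=\{(i,j): x_{ij}\in C\text{, or }\overline x_{i'j}\in C
\text{ for some }i'\ne i\}.
\]
Every pigeon axiom in $\pi$ is a guard, with the uniform distribution on the
edges of its pigeon. There are no extra tests and the veto sets are empty. A
patrol departs when it goes off duty. Let $\mu$ be the union of the patrols on
duty. We construct a walk that maintains the following at the current clause
$C$.
\begin{enumerate}
\item The patrols on duty are those of the guards alert at $C$, and all arrivals
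have been cheap.
\item The set $\mu$ has at most one edge at each hole and is disjoint from
$D(C)$.
\item The clause $C$ is not a pigeon axiom and does not contain two negative
literals with the same hole.
\end{enumerate}
These conditions hold at $\bot$, and the third fails at every axiom. So
maintaining them gives a contradiction.

If $C$ is a weakening, let $C'$ be its premise. If $C$ is a resolvent over
$x_{ij}$, let $C'$ be the premise containing $\overline x_{ij}$ when
$(i,j)\in\mu$, and the premise containing $x_{ij}$ otherwise. Any newly
forbidden edges lie in $E(j)\setminus\mu$. Hence $\mu\cap D(C')=\emptyset$, and
the step is small because $1/s\le\delta/2$.

If $C'$ gains the literal $\overline x_{ij}$, then $(i,j)\in\mu$. So
$(i,j)\notin D(C)$, which means that $C$ has no other negative literal with hole
$j$. By Lemma~\ref{lem:step}, $C'$ is not a pigeon axiom and has at most $W$
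alert guards. We dismiss the patrols of guards that are not alert at $C'$. Then
we use Lemma~\ref{lem:patrol} to give patrols to the newly alert guards, one at
a time. All three conditions now hold at $C'$. \qed

\section{Lower Bounds for Graph FPHP and Perfect Matching Formulas}
\label{sec:main}

We first state the main theorem and derive its consequences. The proof occupies
Sections~\ref{sec:diffuse}--\ref{sec:walk}.

\subsection{Formal Statements of the Lower Bounds}

\begin{theorem}\label{thm:main}
Let $G$ be an $(r,\Delta,(1-\eps)\Delta)$-expander with $m$ pigeons, where
$1/\Delta\le\eps\le1/100$. Put $R=r\Delta$ and
\[
\Lambda=\min\left\{\eps\sqrt{\frac{R}{m^{1/(\eps\Delta)}\log R}}\,,\
\frac{\eps^3r}{R^{100\eps}}\right\}.
\]
Every resolution refutation of $\FPHP(G)$ has length at least
$2^{\lfloor\Lambda/2^{13}\rfloor}$. The same holds for $\PM(G)$ if every hole
has degree at least $2R^4$.
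\end{theorem}

To obtain Theorem~\ref{thm:intro-exp}, take $\eps=1/250$. Then
$m^{1/(\eps\Delta)}=O(1)$, and $r\ge R^{0.9}$ gives $r/R^{100\eps}\ge\sqrt R$.

In the next two corollaries we may assume that $\Delta$ is the smallest integer
allowed, by passing to a random subgraph. We take $r$ from
Lemma~\ref{lem:random}, so that $R\le n$. If $m\ge n^5$, then
by~\eqref{eq:chernoff} all holes have degree at least $2n^4\ge2R^4$
asymptotically almost surely.

\begin{corollary}[Formal version of Theorem~\ref{thm:intro-rand}]
\label{cor:sparse}
For every $0<\gamma<1/2$ there is a constant $c$ such that the following holds.
Let $n<m\le\exp(n^{1/2-\gamma})$, $c\log m/\log n\le\Delta\le n$ and
$G\sim\mathcal G(m,n,\Delta)$. Asymptotically almost surely, $\FPHP(G)$ requires
resolution length $\exp(n^{1/2-\gamma})$, and so does $\PM(G)$ if $m\ge n^5$.
\end{corollary}

\begin{proof}
Take $\eps=\gamma/200$ and $c=4/(\eps\gamma)$. Then $\eps\Delta\ge1$ and
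$m^{1/(\eps\Delta)}\le n^{\gamma/4}$. Hence $R=\Omega(n^{1-\gamma/2})$ and
$r=\Omega(n^{1/2+\gamma/2})$. The two terms in $\Lambda$ are
$\Omega(n^{1/2-3\gamma/8}/\sqrt{\log n})$ and $\Omega(\sqrt n)$.
\end{proof}

The degree is optimal up to the constant. If $\Delta\le\log m/(2\log n)$, then
some $\Delta+1$ pigeons have the same neighbourhood, which gives a refutation of
length $2^{O(\Delta)}$.

\begin{corollary}\label{cor:tight}
Let $n<m\le2^{n^{2/3}}$, $\log m\log n\le\Delta\le n$ and
$G\sim\mathcal G(m,n,\Delta)$. Asymptotically almost surely, $\FPHP(G)$ requires
resolution length
\[
\exp\left(\Omega\left(\min\left\{\frac{\sqrt n}{\log^2n},\
\frac{n}{\log m\,\log^5n}\right\}\right)\right),
\]
and so does $\PM(G)$ if $m\ge n^5$.
\end{corollary}

\begin{proof}
Take $\eps=1/\log n$. Then $m^{1/(\eps\Delta)}\le2$, $R=\Theta(n/\log n)$ and
$R^{100\eps}=O(1)$.
\end{proof}

For $m=\exp(\Theta(\sqrt{n\log n}))$ this matches~\cite{BP97} up to a
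polylogarithmic factor in the exponent. So the square root in
Theorem~\ref{thm:main} cannot be replaced by a larger power.

\begin{corollary}[First half of Theorem~\ref{thm:intro-dense}]
For all $m>n$, resolution requires length
$\exp(\Omega(\sqrt n/\log^{5/2}n))$ to refute $\PM(K_{m,n})$, and hence also to
refute $\FPHP(K_{m,n})$.
\end{corollary}

\begin{proof}
For $m<n^5$ this follows from the bound $\exp(\Omega(n/\log^2m))$
of~\cite{Razb04}. Let $m\ge n^5$, let $n$ be large, and suppose that there is a
refutation of length at most $2^\ell$, where
$\ell=\lfloor c\sqrt n/\log^{5/2}n\rfloor$. By deleting pigeons whose pigeon
axioms are unused, we may assume that $n^5\le m\le2^\ell$.
Corollary~\ref{cor:tight} with $\Delta=n$ now gives
$\ell=\Omega(\min\{\sqrt n/\log^2n,\ n/(\ell\log^5n)\})$. This is false for a
small enough constant $c>0$.
\end{proof}

\subsection{Diffuse Clauses}\label{sec:diffuse}

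We turn to the proof of Theorem~\ref{thm:main}. Let
$\ell=\lfloor\Lambda/2^{13}\rfloor$, which we may assume is at least $1$.
Suppose that $\pi$ is a refutation of $\FPHP(G)$ or $\PM(G)$ of length at most
$2^\ell$. In this section the forbidden edges are
\[
D(C)=\{(i,j): x_{ij}\in C\text{, or }\overline x_{ij'}\in C
\text{ for some }j'\ne j\},
\]
and we write $d_C(i)=|D(C)\cap E(i)|$. Put
\[
K=R^4,\qquad J=\frac{\eps R}8,\qquad
\zeta=\frac{\eps}{6\,m^{1/(\eps\Delta)}},\qquad s=\frac{\zeta J}2 .
\]
We use Section~\ref{sec:guards} with $t=\ell+1$ and $M=R$. The first term of
$\Lambda$ gives $s\ge2^{19}\ell^2\log R$. Since $tq\le4\ell\log R$,
condition~\eqref{eq:s} holds. Using also $\Delta\ge100$, we record that
\begin{equation}\label{eq:sizes}
\frac1\delta\le WT\le s\le J\le\frac R{800},\qquad
\frac hs\le\frac\delta{16},\qquad r\le\frac R{100}.
\end{equation}

\begin{definition}[Diffuse clauses]
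A clause $C\in\pi$ is \emph{diffuse} if there is a probability distribution on
$D(C)$ with mass at most $1/K$ at every pigeon and at most $1/J$ at every hole.
\end{definition}

\begin{lemma}\label{lem:cover}
If $C$ is not diffuse, then there are sets $P_C\subseteq P$ and
$H_C\subseteq H$, with $|P_C|<K$ and $|H_C|<J$, such that every edge of $D(C)$
has its pigeon in $P_C$ or its hole in $H_C$.
\end{lemma}

\begin{proof}
Join a source to all pigeons by arcs of capacity $1/K$, and all holes to a sink
by arcs of capacity $1/J$. Direct the edges of $D(C)$ towards the holes and give
them infinite capacity. There is no flow of value $1$, so there is a cut of
capacity less than $1$. Let $P_C$ and $H_C$ be the pigeons and holes whose arcs
it contains.
\end{proof}

Fix such sets for all clauses that are not diffuse, with
$P_\bot=H_\bot=\emptyset$. Next we reserve a set of holes for the patrols.

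\begin{lemma}\label{lem:zone}
There is a set $Z\subseteq H$ such that
\begin{enumerate}
\item $|N(i)\cap Z|\le\eps\Delta$ for every pigeon $i$, and
\item for every diffuse $C\in\pi$ there is a distribution $\nu_C$ on
$D(C)\cap E(Z)$ with mass at most $1/s$ at every hole and at most $R^{-3}$ at
every pigeon.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each hole in $Z$ independently with probability $\zeta$. Let
$a=\lfloor\eps\Delta\rfloor+1\ge2$. A given pigeon violates part~1 with
probability at most $\binom\Delta a\zeta^a\le(\eu\zeta/\eps)^a\le1/(4m)$.

Let $\nu$ witness that $C$ is diffuse. Then $J\nu(E(Z))$ is a sum of independent
variables in $[0,1]$ with expectation $\zeta J=2s$. So $\nu(E(Z))\ge\zeta/2$,
except with probability $\eu^{-s/4}\le2^{-\ell-1}$.

By a union bound, some $Z$ avoids all these bad events. Let $\nu_C$ be $\nu$
conditioned on $E(Z)$. Conditioning multiplies masses by at most
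$2/\zeta=J/s\le R$, which gives both bounds in part~2.
\end{proof}

The guards are the diffuse clauses $C$ with their distributions $\nu_C$. There
are at most $2^\ell=2^{t-1}$ of them.

\subsection{Heavy Pigeons}

On the remaining clauses we follow~\cite{Razb03,dRNRS25}, except that we filter
only the pigeons in $P_C$. Put
\[
g=6\eps\Delta,\qquad t'=\Bigl\lfloor\frac1{12\eps}\Bigr\rfloor,\qquad
\alpha=R^{100\eps},\qquad \lambda=\lceil\eps^{-2}\rceil,\qquad w'=\lambda h .
\]
Since $t'-1\ge1/(25\eps)$, we have $\alpha^{t'-1}\ge K$. Since
$w'\le10\ell/\eps^2$, the second term of $\Lambda$ gives
\begin{equation}\label{eq:heavy}
54\alpha w'\le\eps r/8 .
\end{equation}
For every clause $C$ that is not diffuse, consider the function equal to
$d_C(i)/g$ on $P_C$ and to $0$ on the other pigeons. Lemma~\ref{lem:filter},
with parameters $t'$, $\alpha$ and $w'$, gives thresholds $\eta_i\in[t']$. Note
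that $g\le\eta_ig\le\Delta/2$.

\begin{definition}[Heavy pigeons, crowded and plain clauses]
Let $C$ be a clause that is not diffuse. A pigeon $i\in P_C$ is \emph{heavy} if
$d_C(i)\ge\eta_ig$, and \emph{super-heavy} if $d_C(i)\ge(\eta_i+1)g$. The clause
is \emph{crowded} if it has at least $w'$ super-heavy pigeons, and \emph{plain}
otherwise.
\end{definition}

We attach a set $S_C$ of at most $r$ pigeons to every clause.
\begin{itemize}
\item If $C$ is diffuse, then $S_C=\emptyset$.
\item If $C$ is crowded, then $S_C$ is a set of exactly $w'$ super-heavy
pigeons.
\item If $C$ is plain, let $B_C$ consist of $H_C$ and all neighbours of heavy
pigeons. By the filter lemma and~\eqref{eq:heavy},
$|B_C|\le J+54\alpha w'\Delta\le\eps R/4$. Let $S_C$ be the set given by
Lemma~\ref{lem:closure} for $B=B_C$.
\end{itemize}
In particular, $\bot$ is plain and $S_\bot=\emptyset$.

\begin{lemma}\label{lem:light}
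If $C$ is plain and $i\notin S_C$, then $d_C(i)<\eta_ig$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure} with $X=\{i\}$, at least $(1-3\eps)\Delta$ neighbours
of $i$ lie outside $B_C$. So $i$ is not heavy, which settles the case
$i\in P_C$. If $i\notin P_C$, then all its forbidden edges lead to
$H_C\subseteq B_C$, and $d_C(i)\le3\eps\Delta<g$.
\end{proof}

The next lemma will keep the walk away from crowded clauses. It leaves room for
$h$ pigeons that are placed by other means. Put
$k_i=\lceil(1-5\eps)\Delta-\eta_ig\rceil$, so that $1\le k_i\le|N(i)|$.

\begin{lemma}\label{lem:U}
There is a nonempty set $U\subseteq\prod_iN(i)$ such that
\begin{enumerate}
\item if $f\in U$, $F\subseteq N(i)$ and $|F|\ge k_i$, then $f(i)$ can be reset
to some element of $F$ without leaving $U$, and
\item if $f\in U$ and $C$ is crowded, then $(i,f(i))\in D(C)$ for more than $h$
pigeons $i\in S_C$.
\end{enumerate}
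\end{lemma}

\begin{proof}
For every crowded $C$ and every $X\subseteq S_C$ of size $w'-h$, take the box of
all $f$ with $(i,f(i))\notin D(C)$ for all $i\in X$. A super-heavy pigeon $i$
has at most
\[
\Delta-(\eta_i+1)g\le k_i-\eps\Delta\le(1-\eps)k_i
\]
edges outside $D(C)$. So the total weight of the boxes is at most
\[
2^\ell\binom{w'}h(1-\eps)^{w'-h}
\le\bigl(2\eu\lambda\,\eu^{-\eps(\lambda-1)}\bigr)^h
\le\bigl(11\eps^{-2}\eu^{1-1/\eps}\bigr)^h<1 .
\]
Apply Lemma~\ref{lem:box}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:walk}

The adversary holds a matching $\mu$ and a point $f\in U$. Every edge enters
$\mu$ either as a \emph{regular} edge or as part of a token. A token is a patrol
or, for $\PM(G)$, a single edge chosen to cover a hole. When an edge leaves
$\mu$ it also leaves its token. A token departs once it is empty, so a patrol
that goes off duty may stay present.

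There is one extra test for every $C\in\pi$. On it, a token scores the number of
its edges with a pigeon in $S_C$. Scores never increase. So, as long as all
arrivals are cheap,
\begin{equation}\label{eq:few}
\text{for every $C\in\pi$, at most $h$ pigeons of $S_C$ are matched by token
edges.}
\end{equation}

We construct a walk that maintains the following at the current clause $C$.
\begin{itemize}
\item[(I1)] The clause $C$ is plain and has at most $W$ alert guards.
\item[(I2)] The matching $\mu$ is disjoint from $D(C)$ and covers $S_C$. For
$\PM(G)$ it also covers $H_C$.
\item[(I3)] The patrols on duty are those of the guards alert at $C$, and they
are contained in $\mu$. Every other edge of $\mu$ has its pigeon in $S_C$ or its
hole in $H_C$.
\item[(I4)] Every regular edge $(i,j)$ has $j\notin Z$ and $f(i)=j$.
\item[(I5)] All arrivals have been cheap.
\end{itemize}
These hold at $\bot$ with $\mu=\emptyset$ and any $f\in U$.

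\paragraph{The invariants fail at every axiom.}
Suppose that they hold at an axiom $C$. If $C$ is a pigeon or functionality
axiom for $i$, then $E(i)\subseteq D(C)$. So $d_C(i)\ge\Delta/2\ge\eta_ig$, and
$i\in S_C$ by Lemma~\ref{lem:light}. This contradicts (I2).

If $C=\overline x_{ij}\vee\overline x_{i'j}$, then $d_C(i)$ and $d_C(i')$ are at
least $(1-\eps)\Delta-1\ge\Delta/2$. So both pigeons lie in $S_C$, and (I2)
forces both to be matched to $j$, which is impossible.

If $C$ is the onto axiom for $j$, then $D(C)=E(j)$ has at least $2K$ edges. So
$j\in H_C$ by Lemma~\ref{lem:cover}, again contradicting (I2).

It remains to show that the invariants can be carried from $C$ to a premise.

\paragraph{Choosing the premise.}
If $C$ is a weakening, let $C'$ be its premise. If $C$ is a resolvent over
$x_e$, let $C'$ be the premise containing $\overline x_e$ when $e\in\mu$, and
the premise containing $x_e$ otherwise. Then $\mu\cap D(C')=\emptyset$. All
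edges of $D(C')\setminus D(C)$ share one pigeon, and there is at most one such
edge if that pigeon is unmatched. In particular the step is small, because
$R^{-3}\le\delta/2$. Also, by (I2) and Lemma~\ref{lem:light},
\begin{equation}\label{eq:unmatched}
d_{C'}(i)<\eta_ig+1\le\eta_ig+\eps\Delta
\qquad\text{for every unmatched pigeon $i$.}
\end{equation}

By Lemma~\ref{lem:step}, $C'$ is not diffuse and has at most $W$ alert guards.
Suppose that $C'$ is crowded. The pigeons of $S_{C'}$ are super-heavy, so they
are all matched by~\eqref{eq:unmatched}. By~\eqref{eq:few}, all but at most $h$
of them are matched by regular edges. These edges have the form $(i,f(i))$ and
lie outside $D(C')$, contradicting part~2 of Lemma~\ref{lem:U}. So $C'$ is
plain, and (I1) holds at $C'$.

We now update $\mu$ in four stages. Throughout, $\mu$ consists of at most $W$
patrols on duty together with edges that meet
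$S_C\cup S_{C'}\cup H_C\cup H_{C'}$. Hence $|\mu|\le WT+2(r/4+J)\le R/2$
by~\eqref{eq:sizes}, and there are never more than $M=R$ tokens.

\paragraph{Stage 1: matching pigeons.}
Let $X$ be the set of unmatched pigeons in $S_{C'}$. It is disjoint from $S_C$
and has size at most $r/4$. Lemma~\ref{lem:closure} gives disjoint sets
$F_i\subseteq N(i)\setminus(B_C\cup N(S_C))$, for $i\in X$, each of size at
least $(1-3\eps)\Delta$.

Remove from $F_i$ the holes in $Z$ and the holes $j$ with $(i,j)\in D(C')$. By
Lemma~\ref{lem:zone} and~\eqref{eq:unmatched}, more than
$(1-5\eps)\Delta-\eta_ig$ holes remain, and hence at least $k_i$. None of them
is covered by $\mu$, since by (I3) all covered holes lie in
$Z\cup N(S_C)\cup H_C$. For each $i\in X$ in turn, use Lemma~\ref{lem:U} to
reset $f(i)$ to a remaining hole of $F_i$, and add $(i,f(i))$ to $\mu$ as a
regular edge. The other coordinates of $f$ do not change, so (I4) is preserved.

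\paragraph{Stage 2: covering holes.}
This stage is only for $\PM(G)$. Consider each uncovered hole $j\in H_{C'}$ in
turn. By (I2) we have $j\notin H_C$. So fewer than $K$ edges at $j$ lie in
$D(C)$, and at most $K$ lie in $D(C')$. At least $2K-K-R\ge K/2$ edges at $j$
are therefore outside $D(C')$ and have an unmatched pigeon.

A uniformly random such edge, viewed as a token, satisfies
$\Ex\,2^\sigma\le1+2r/K\le1+1/(4M)$ on every extra test. It scores $0$ on all
other tests. By Lemma~\ref{lem:sampling}, some choice has a cheap arrival, and
we add it to $\mu$.

\paragraph{Stage 3: releasing edges.}
Take the patrols of guards that are not alert at $C'$ off duty. Then delete from
$\mu$ every edge that is not in a patrol on duty, has no pigeon in $S_{C'}$, and
has no hole in $H_{C'}$.

\paragraph{Stage 4: new patrols.}
Sample a patrol for each newly alert guard $u$ in turn. The veto set consists of
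\begin{itemize}
\item the edges at pigeons that are covered by $\mu$ or by an edge accepted
earlier, and
\item the edges at holes of $Z$ that $\mu$ matches to pigeons in $S_{C'}$.
\end{itemize}
The first kind involves at most $R$ pigeons, so it has $\nu_u$-mass at most
$R^{-2}\le\delta/16$. By (I4), holes of $Z$ are covered only by token edges. So
by~\eqref{eq:few} the second kind involves at most $h$ holes, and it has mass at
most $h/s\le\delta/16$. The veto set thus has mass at most $\delta/8$, as
required.

For an extra test, each of the $T\le R$ draws has its pigeon in the relevant set
with probability at most $rR^{-3}$. Hence
\[
\Ex\,2^\sigma\le(1+rR^{-3})^T\le\eu^{1/(100R)}\le1+\frac1{4M}.
\]
Lemma~\ref{lem:patrol} now gives a nonempty patrol with a cheap arrival. It is a
matching, it avoids $D(C')$, and its pigeons are unmatched.

Add the patrol to $\mu$, and delete any older edge that shares a hole with it.
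Such a hole lies in $Z$ and stays covered. By the acceptance rule, the deleted
edge is not in a patrol on duty, and its pigeon is not in $S_{C'}$. So $\mu$
remains a matching that covers $S_{C'}$ and, for $\PM(G)$, also $H_{C'}$.

After Stage~4, conditions (I1)--(I5) hold at $C'$. The walk therefore reaches an
axiom at which they hold, which we have shown to be impossible. This proves
Theorem~\ref{thm:main}. \qed

\section{Concluding Remarks}\label{sec:concl}

We have shown that constant expansion suffices for exponential resolution lower
bounds on weak pigeonhole and perfect matching formulas. We have also shown that
the weak pigeonhole principle with sufficiently many pigeons has resolution
complexity $\exp(n^{1/2\pm o(1)})$ in all three versions.

For $\PHP(K_{m,n})$ our bounds follow the whole trade-off between $m$ and proof
length, up to logarithmic factors in the exponent. For $\FPHP(K_{m,n})$ we do not
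know whether the exponent $n/\log m$ is correct when $\log m\ll\sqrt n$. Our
proof uses up to $2^\ell$ clauses as guards, so it pays a factor $\ell$ where one
would hope to pay $\log m$. Removing this loss might also give an exponent
$r/\mathrm{polylog}\,m$ under constant expansion.

Our constant $\eps$ is small, and we have not tried to optimize it. It would be
interesting to know whether any expansion factor bounded away from $1$ is enough.
Finally, treating wide clauses as guards needs mainly that the adversary can
satisfy a few random literals of such a clause. This may be useful for other
overconstrained formulas, such as encodings of Nisan--Wigderson
generators~\cite{ABRW04}.

\end{document}
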